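\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=0.95in]{geometry}
\usepackage[hidelinks]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\id}{\mathbf{1}}
\newcommand{\nn}{\mathbf{n}}
\newcommand{\M}{\mathsf{M}}
\newcommand{\Su}{\mathsf{S}}
\newcommand{\Ev}{\Omega_\emptyset}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\PD}{PD}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\title{The Macroscopic Loops of the Ising Model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A random current of the Ising model splits into loops when its edges are paired at random at every vertex. The long loops of such models are conjectured to have lengths of the order of the volume, with a Poisson--Dirichlet joint law, in all dimensions $d\geq 3$. We prove this for the random current and for the loop O(1) model on $\Z^d$, $d\geq3$, at every $\beta>\beta_c$. The rescaled lengths converge to $\PD(1/2)$, their total is the density of the infinite loops in infinite volume, and each macroscopic loop is spread uniformly over the box. We also show that there are infinitely many infinite loops and that they lie in a single, one-ended cluster, which answers a question of Hansen and Klausen for $d\geq3$. The proof is non-perturbative. It rests on a bound for the Dirichlet energy of pairing probabilities in the uniform even subgraph of an arbitrary graph.
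\end{abstract}

\maketitle

\section{Introduction}
The high-temperature expansions of the Ising model turn it into a gas of closed loops \cite{Aiz,BFS}. In three and more dimensions, magnetic order is expected to appear in this gas as a condensation. A positive fraction of the total length should sit in a few loops, each of which is as long as the system has sites, and these loops should share that length according to a universal random law. The aim of this paper is to prove this picture in the whole ordered phase.

Let $G=(V,E)$ be a finite graph. Consider the functions $\nn\in\N_0^E$ such that $\sum_{e\ni v}\nn_e$ is even for every $v\in V$, and give $\nn$ a probability proportional to $\prod_{e}w(\nn_e)$. The choice $w(j)=\beta^j/j!$ defines the sourceless \emph{random current}. The choice $w(0)=1$, $w(1)=x=\tanh\beta$ and $w(j)=0$ for $j\geq2$ defines the \emph{loop O(1) model}. We treat the two models together. Think of $e$ as carrying $\nn_e$ parallel \emph{links}, and at each vertex, independently, pair the incident links uniformly at random. The pairings join the links into closed trails, which we call \emph{loops}. The length $|\gamma|$ of a loop is its number of links.

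Let $\Lambda_L=[-L,L]^d\cap\Z^d$, and let $\mu_L$ be the law of the links and pairings on $\Lambda_L$, with either free or periodic boundary conditions. List the loops as $\gamma_1,\gamma_2,\dots$ in order of decreasing length, followed by empty ones. Let $\beta_c$ be the critical inverse temperature of the Ising model on $\Z^d$. For $\beta>\beta_c$, the measures $\mu_L$ converge to a measure $\mu$ on $\Z^d$ \cite{HKmix}, under which a loop may also be a bi-infinite trail. Let $\theta=\theta(\beta)$ be the expected number of links per site that lie on infinite loops under $\mu$.

The Poisson--Dirichlet law $\PD(1/2)$ is the law of the decreasing rearrangement of
$$Y_1,\ (1-Y_1)Y_2,\ (1-Y_1)(1-Y_2)Y_3,\ \dots,$$
where the $Y_i$ are independent with law $\operatorname{Beta}(1,1/2)$. For a continuous function $f$ on $[-1,1]^d$, we write $\bar f$ for its mean and $f(\lambda/L)$ for its value at the rescaled position of a link $\lambda$.

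\begin{theorem}\label{thm:main}
Let $d\geq3$ and $\beta>\beta_c$. For the random current and for the loop O(1) model, $\theta>0$ and, as $L\to\infty$,
$$
\left(\frac{|\gamma_1|}{\theta|\Lambda_L|},\frac{|\gamma_2|}{\theta|\Lambda_L|},\dots\right)\longrightarrow\PD(1/2)
$$
in the sense of finite-dimensional distributions. Moreover, the loops are equidistributed: for every continuous $f$,
$$
\max_j\frac1{|\Lambda_L|}\Big|\sum_{\lambda\in\gamma_j}\big(f(\lambda/L)-\bar f\big)\Big|\longrightarrow0\quad\text{in probability.}
$$
\end{theorem}

The terms of $\PD(1/2)$ sum to one. Hence the macroscopic loops account for the full density $\theta$, and the loops with $1\ll|\gamma|\ll|\Lambda_L|$ carry no density. The range of $\beta$ is optimal, see Remark~\ref{rem:sharp}.

A \emph{cluster} is a connected component of the graph of edges with $\nn_e\geq1$. Having shown that the infinite cluster of the double random current has one end, Hansen and Klausen asked whether the same holds for the loop O(1) model and for the single current \cite[Question 3.1]{HKend}. For $d\geq3$, this follows from the abundance of infinite loops.

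\begin{corollary}\label{cor:ends}
Let $d\geq3$ and $\beta>\beta_c$. In both models, $\mu$-almost surely, there are infinitely many infinite loops, and there is a unique infinite cluster, which is one-ended.
\end{corollary}

\subsection{Prior work. Long loops and the Poisson--Dirichlet conjecture}
That loop models in dimensions $d\geq3$ should have Poisson--Dirichlet lengths was conjectured by Goldschmidt, Ueltschi and Windridge \cite{GUW}. Field-theoretic and numerical evidence was given by Nahum, Chalker, Serna, Ortu\~no and Somoza \cite{NCSOS}. Benassi and Ueltschi \cite[Section 4.1]{BU} stated the conjecture for random wire models with loop weight $\alpha$ at large coupling, with predicted limit $\PD(\alpha/2)$. The random current with uniform pairings is their model with $\alpha=1$ and $e^{-U(n)}=1/(2n-1)!!$. So Theorem~\ref{thm:main} proves their conjecture on loop lengths for the Ising model, and it does so up to the critical point.

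The Poisson--Dirichlet law was proved by Schramm for random transpositions \cite{Sch}, and it is known for spatial permutations in which the positions can be integrated out \cite{BeU,EP}. On the lattice, Benassi and Ueltschi identified the even loop correlations of the XY model \cite{BU}, and Quitmann and Taggi proved the existence of macroscopic loops for spin O($N$) models with $N\geq2$ at low temperature \cite{QT}. These lattice results use a continuous spin symmetry and reflection positivity. For the Ising model there is no continuous symmetry, and the spin correlations do not record which links belong to the same loop.

For the clusters of the two models, Hansen, Kj\ae r and Klausen proved percolation at low temperature and polynomial lower bounds on connection probabilities for all $\beta>\beta_c$ \cite{HKK}. Uniqueness of the Gibbs measure and mixing are proved in \cite{HKmix}, see also \cite{GPPS}.

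The effect of moving a source around a vertex of degree three (Step 2 in the proof of Proposition~\ref{prop:energy}) is Smirnov's colour switching \cite{Smi}, in the form given by Khristoforov and Smirnov \cite{KS}. In the plane, the loops of a uniform even subgraph are percolation interfaces, and these were recently related to electrical networks in the proof of Benjamini's conjecture on transient triangulations \cite{Tri}. We do not use that result. Lemma~\ref{lem:freq} is in the spirit of the indistinguishability theorem of Lyons and Schramm \cite{LS}, and the use of two spanning trees in Lemma~\ref{lem:surgery} goes back to Jaeger \cite{Jae}.

\subsection{Proof idea.}
Cut the long loops at $k$ randomly chosen links. The pieces pair up the $2k$ loose ends, and the theorem will follow once this pairing is shown to be asymptotically uniform.

A loose end behaves like a source. On an arbitrary graph, we regard the probability of a given pairing in the uniform even subgraph as a function of the position of one source, and show that its Dirichlet energy is bounded independently of the size of the graph. The reason is that its gradient is described by a matrix which counts theta-shaped subgraphs, and this matrix is squeezed between two sums of squares. In dimensions $d\geq3$, a function of bounded energy is close to a constant on most of any large set. So a source whose position is spread over a large set may be moved to a uniformly random position, and sources at independent uniform positions are exchangeable.

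The two ends of a cut link are not spread out, since they are adjacent. We therefore first cut only at links in the middle of a long straight piece of loop, which we call a handle. Removing a handle leaves two sources at random places on a long segment. Handles are very rare, but every local pattern has the same frequency along all infinite loops. Since sliding a cut along its loop does not change the pairing, the handles are representative of all links on long loops.

\section{Proof of the main result}

\subsection{Preliminaries}
Fix $d\geq3$ and $\beta>\beta_c$. Constants $c,C>0$ depend only on $d$, $\beta$ and the number $k$ of cuts. Distances in $\Z^d$ are taken in the supremum norm, and $\Lambda_n(v)=v+\Lambda_n$. For a finite multigraph $G$ and a set of edges $\eta$, let $\partial\eta$ be its set of \emph{sources}, that is, of vertices of odd degree. Let $\Ev(G)=\{\eta\mid\partial\eta=\emptyset\}$. If $G$ has $\kappa(G)$ components, then $|\Ev(G)|=2^{|E(G)|-|V(G)|+\kappa(G)}$. By taking symmetric differences,
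\begin{equation}\label{eq:coset}
|\{\eta\mid\partial\eta=A\}|=\begin{cases}|\Ev(G)|&\text{if every component contains an even number of points of }A,\\0&\text{otherwise.}\end{cases}
\end{equation}

We use two known results about the ordered phase.
\begin{itemize}
\item[(A)] \cite[Theorems 1.1 and 1.2]{HKmix}. In both models, the measures on $\Lambda_n$ with an arbitrary even set of sources on the boundary converge, as $n\to\infty$, to one and the same Gibbs measure. This measure is translation invariant and mixing.
\item[(B)] \cite[Theorem 3.1]{Pis} and \cite{Bod}. Consider the FK-Ising model with $p=1-e^{-2\beta}$ on $\Lambda_{2n}$, with any boundary condition. With probability at least $1-Ce^{-cn}$, its restriction to $\Lambda_n$ has exactly one cluster of diameter at least $n$, and this cluster has diameter $2n$.
\end{itemize}
A \emph{configuration} consists of links and pairings. The measure $\mu$ is the limit in (A) together with independent uniform pairings, so it is ergodic. A \emph{finite modification} of a configuration is another configuration of the same model that agrees with it outside a finite box. By the Gibbs property, if an event holds almost surely, then almost surely it holds for all finite modifications.

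An \emph{observable} $h(\lambda)$ is a bounded, translation-covariant function of a configuration and one of its directed links $\lambda$. It is \emph{local} if it depends only on the configuration within a bounded distance of $\lambda$, and \emph{symmetric} if it does not depend on the direction of $\lambda$. Put
$$
\M[h]=\mu\Big[\sum_{\lambda\text{ starting at }0}h(\lambda)\Big].
$$
Let $\chi_n(\lambda)$ be the indicator that the loop of $\lambda$ has length greater than $n$, and $\chi_\infty(\lambda)$ the indicator that it is infinite. Then $\chi_n$ is local and $\M[\chi_\infty]=2\theta$. Let $\Su\lambda$ be the directed link following $\lambda$ along its loop. Since $\Su$ is a translation-covariant bijection, the mass-transport principle gives $\M[h\circ\Su]=\M[h]$. We write $h^{(n)}=\frac1n\sum_{j=0}^{n-1}h\circ\Su^j$.

For every local observable $h$ and every continuous $f$, under $\mu_L$,
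\begin{equation}\label{eq:lln}
\frac1{|\Lambda_L|}\sum_{\lambda\text{ directed}}f(\lambda/L)h(\lambda)\longrightarrow\bar f\,\M[h]\qquad\text{in }L^q\text{ for all }q<\infty.
\end{equation}
Indeed, given the links outside a box, those inside follow the model with some boundary sources. By (A), local variables at distant points in the bulk are therefore asymptotically independent, with laws given by $\mu$. Also, all moments of $\nn_e$ are uniformly bounded, because for the current $\nn_e$ is, given its parity, a Poisson variable conditioned on that parity.

Finally, let $\lambda_1,\dots,\lambda_k$ be directed links, no two with the same underlying link. Cut each $\lambda_i$ in the middle, and label its first half by $2i-1$ and its second half by $2i$. The pieces of loops between the cuts define a pairing $\Pi(\lambda_1,\dots,\lambda_k)$ of $\{1,\dots,2k\}$. There are $(2k-1)!!$ such pairings.

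\subsection{Moving a source}
This subsection concerns arbitrary finite graphs.

Let $H$ be a finite simple graph of maximal degree at most three. A \emph{dart} is a vertex of degree three together with an incident edge. A \emph{theta} between two vertices $u\neq u'$ is a set of edges $\eta$ with $\partial\eta=\{u,u'\}$ which contains three internally disjoint paths from $u$ to $u'$. We call these paths its \emph{branches}. For darts $a,b$ at different vertices, set
$$
\Theta_H(a,b)=\frac{|\{\text{thetas with a branch that begins with }a\text{ and ends with }b\}|}{|\Ev(H)|}.
$$
For darts at the same vertex, set $\Theta_H(a,b)=0$. In the space $\ell^2$ of functions on darts, let $P$ be the orthogonal projection onto the functions whose three values at each vertex sum to zero. The matrix $\Theta_H$ is symmetric. Each of its $3\times3$ blocks is a linear combination of permutation matrices, so it commutes with $P$.

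\begin{lemma}\label{lem:theta}
The operator $\Theta_HP$ has norm at most $1$.
\end{lemma}
\begin{proof}
Let $\alpha=P\alpha$. We must show that $|\langle\alpha,\Theta_H\alpha\rangle|\leq\|\alpha\|^2$. Let $\eta$ be uniform in $\Ev(H)$. It is a union of vertex-disjoint cycles, and we orient each of them arbitrarily. A vertex $u$ of degree three on such a cycle $\gamma$ has an incoming dart $i(u)$, an outgoing dart $o(u)$ and a third dart $t(u)$. Divide these vertices of $\gamma$ into classes $U$, two of them being in the same class if they are connected in $H\setminus E(\gamma)$. Define
$$
X=\sum_{\gamma\subseteq\eta}\sum_U\Big(\sum_{u\in U}\alpha(t(u))\Big)^2,\qquad
Y=\sum_{\gamma\subseteq\eta}\sum_U\Big(\sum_{u\in U}\big(\alpha(o(u))-\alpha(i(u))\big)\Big)^2.
$$
Expand the squares. The diagonal terms contribute at most $\|\alpha\|^2$ to $X$ and at most $2\|\alpha\|^2$ to $Y$.

For the other terms, fix a cycle $\gamma$ of $H$ and two distinct vertices $u,u'\in\gamma$ of degree three. There are $|\Ev(H\setminus E(\gamma))|$ even subgraphs containing $\gamma$. By \eqref{eq:coset}, this is also the number of edge sets in $H\setminus E(\gamma)$ with sources $\{u,u'\}$ if $u$ and $u'$ are in the same class, and otherwise there are no such sets. Adding $\gamma$ to these sets gives exactly the thetas between $u$ and $u'$ in which $\gamma$ is the union of two branches. So the expectation of the off-diagonal terms is $|\Ev(H)|^{-1}$ times a sum over ordered pairs $(u,u')$, over thetas between them, and over the three choices of the branch that is not in $\gamma$.

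Fix a theta, and let $\alpha_s$ and $\alpha'_s$, $s=1,2,3$, be the values of $\alpha$ at the two ends of its branch $s$. In the case of $X$, the three choices contribute $\sum_s\alpha_s\alpha'_s$. In the case of $Y$, the cycle enters $u'$ along the branch by which it leaves $u$, so they contribute
$$
-\sum_{r<s}(\alpha_r-\alpha_s)(\alpha'_r-\alpha'_s)=-3\sum_s\alpha_s\alpha'_s,
$$
where we used $\sum_s\alpha_s=0$. Therefore
$$
0\leq\E[X]\leq\|\alpha\|^2+\langle\alpha,\Theta_H\alpha\rangle\qquad\text{and}\qquad0\leq\E[Y]\leq2\|\alpha\|^2-3\langle\alpha,\Theta_H\alpha\rangle.\qedhere
$$
\end{proof}

Now let $G$ be a finite connected multigraph with at least two vertices, and let $z_1,\dots,z_{2k}$ be vertices of $G$, not necessarily distinct. Attach to $z_i$ a half-edge labelled $i$, called a \emph{leg}. Choose uniformly a set of edges which, together with the legs, has even degree everywhere, and pair these edges and legs uniformly at each vertex. The trails starting at the legs define a pairing of $\{1,\dots,2k\}$. Let $p_G(\pi;z_1,\dots,z_{2k})$ be the probability that it equals $\pi$.

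\begin{proposition}\label{prop:energy}
Fix $\pi$ and $z_2,\dots,z_{2k}$. Put $F(v)=p_G(\pi;v,z_2,\dots,z_{2k})$ and $\Delta_v=\deg_G(v)+2k$. Then there is a function $g\geq0$ on the vertices with $\|g\|_2\leq6k$ such that, for all neighbours $v,v'$,
$$
|F(v)-F(v')|\leq\sqrt{\Delta_v}\,g(v)+\sqrt{\Delta_{v'}}\,g(v').
$$
\end{proposition}
\begin{proof}
\textbf{Step 1: Reduction to degree three.}
Regard the legs $2,\dots,2k$ as pendant edges ending in leaves with the same labels. Replace each vertex $v$ of $G$ by a cycle $Z_v$ with one vertex for each incident edge or leg. Attach these edges and legs to $Z_v$ in a uniformly random cyclic order, independently for different $v$. Then subdivide every edge twice. The result is a random connected simple graph $H$ of maximal degree three. For a vertex $y$ of degree two, choose uniformly an edge set whose sources are $y$ and the leaves. Let $F^H(y)$ be the probability that its $k$ paths realise $\pi$, where $y$ has label $1$.

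We claim that $F(v)=\E[F^H(y)]$, where $y$ lies on a uniformly chosen edge of $Z_v$. Indeed, placing $y$ amounts to inserting leg $1$ at a uniform position in the cyclic order at $v$. Every admissible edge set of $G$ extends in exactly two ways to each cycle, so the uniform measure on $H$ projects to the uniform measure on $G$. Given the projection, the cycles induce independent pairings at the vertices of $G$. The law of each of them is invariant under permutations, and hence uniform.

\textbf{Step 2: Moving the source in $H$.}
Fix $H$. If $y,y'$ are neighbours of degree two, then $\eta\mapsto\eta\triangle\{yy'\}$ moves the source without changing the pairing, so $F^H(y)=F^H(y')$.

Let $u$ have degree three. For a dart $a$ at $u$, let $y_a$ be the corresponding neighbour of $u$. The map $\eta\mapsto\eta\triangle\{uy_a\}$ is a bijection from the sets whose sources are $u$ and the leaves to the sets whose sources are $y_a$ and the leaves. If $u$ has degree one in $\eta$, the pairing of the image does not depend on $a$. The same holds if $u$ has degree three in $\eta$ and lies on a cycle of $\eta$. In the remaining case, $\eta$ contains three arms from $u$ to three leaves. In the image, $y_a$ is then joined to the leaf at the end of the arm through $a$, and the other two leaves are joined to each other.

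Let $m$ be the partner of $1$ in $\pi$. We have shown that
\begin{equation}\label{eq:tripod}
F^H(y_a)=(\text{a quantity depending only on }u)+\sum_{\{r,s\}}\frac{N_{r,s}(a)}{|\Ev(H)|},
\end{equation}
where $\{r,s\}$ runs over the $k-1$ pairs of $\pi$ other than $\{1,m\}$. Here $N_{r,s}(a)$ counts the sets $\eta$ in which the arm through $a$ ends at $m$, the other two arms end at $r$ and $s$, and the remaining $2k-4$ leaves are joined according to $\pi$.

\textbf{Step 3: The energy bound.}
Fix $\{r,s\}$. Let $\Gamma$ run over the families of disjoint paths joining the remaining leaves according to $\pi$. Let $H-\Gamma$ be the graph obtained by deleting the vertices of $\Gamma$. Form $H_\Gamma$ from it by identifying the leaves $m,r,s$ to one vertex, and let $b$ be the dart at this vertex that comes from $m$. The sets counted by $N_{r,s}(a)$ with a given $\Gamma$ correspond to the thetas of $H_\Gamma$ with a branch from $a$ to $b$. Thus
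$$
N_{r,s}(a)=\sum_\Gamma|\Ev(H_\Gamma)|\,\Theta_{H_\Gamma}(a,b),
$$
where a term is zero if $a$ is not a dart of $H_\Gamma$. Identifying two vertices at most doubles the number of even subgraphs. Also, the union of $\Gamma$ with an even subgraph of $H-\Gamma$ determines both, and its sources are the $2k-4$ remaining leaves. By \eqref{eq:coset},
$$
\sum_\Gamma|\Ev(H_\Gamma)|\leq4\sum_\Gamma|\Ev(H-\Gamma)|\leq4|\Ev(H)|.
$$
Lemma~\ref{lem:theta} gives $\|P\,\Theta_{H_\Gamma}(\cdot,b)\|\leq1$. Since $P$ acts vertex by vertex and annihilates the first term of \eqref{eq:tripod}, the image under $P$ of the function $a\mapsto F^H(y_a)$ has norm at most $4(k-1)$. Let $\osc(u)$ be the largest difference between the three values of this function at $u$. Then
$$
\sum_u\osc(u)^2\leq32(k-1)^2\leq(6k)^2.
$$

If $v,v'$ are neighbours in $G$, then for vertices $y\in Z_v$ and $y'\in Z_{v'}$ of degree two, $|F^H(y)-F^H(y')|$ is at most the sum of $\osc(u)$ over $Z_v\cup Z_{v'}$. The cycle $Z_v$ has at most $\Delta_v$ vertices of degree three. By Step 1 and the Cauchy--Schwarz inequality, we may take $g(v)^2=\E[\sum_{u\in Z_v}\osc(u)^2]$.
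\end{proof}

\subsection{Handles}
Fix an integer $K\geq1$. For $y\in\Z^d$, let $B(y)=\Lambda_{2K}(y)$ and
$$
T^-(y)=\{y-je_1\mid0\leq j<K\},\qquad T^+(y)=\{y+je_1\mid1\leq j\leq K\}.
$$
Let $Q(y)$ be the set of edges of the segment with vertex set $T^-(y)\cup T^+(y)$.

\begin{definition}
A configuration has a \emph{handle} at $y$, with ends $t^-\in T^-(y)$ and $t^+\in T^+(y)$, if the following hold. Every edge of $B(y)$ carries at most one link. An edge of $Q(y)$ carries a link exactly when it lies between $t^-$ and $t^+$. Consecutive links on $Q(y)$ are paired. The link on the edge $\{y,y+e_1\}$ is the \emph{centre} of the handle.
\end{definition}

Let $h_K(\lambda)=0$ unless $\lambda$, in either direction, is the centre of a handle. If it is the centre of a handle at $y$, let
$$
h_K(\lambda)=c_K\prod_{e\in E(B(y))}\frac1{w(\nn_e)}\ \prod_{v\text{ strictly between }t^-\text{ and }t^+}\Big(\sum_{e\ni v}\nn_e-1\Big).
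$$
This is a symmetric local observable. Given the links outside $\Lambda_{2K+1}(y)$, the probability of a handle at $y$ is bounded below by a positive constant depending on $K$: close the handle to a rectangle, leave the rest of $B(y)$ empty, and repair the parities in the outer layer. We can therefore choose $c_K$ so that $\M[h_K]=1$.

Let $N=\lfloor\sqrt L\rfloor$ and $D=\Lambda_{L-3N}$. Call $\mathbf y=(y_1,\dots,y_k)$ \emph{admissible} if the boxes $B(y_i)$ are disjoint and contained in $D$. For such $\mathbf y$, restrict $\mu_L$ to the event that there are handles at all the $y_i$, with centres $\lambda_i$, and weight it by $\prod_ih_K(\lambda_i)$. Let $\nu_{\mathbf y}$ be the resulting measure, normalised to have mass one.

\begin{proposition}\label{prop:handles}
For every $k$, there are numbers $\varepsilon_k(K)$, tending to $0$ as $K\to\infty$, with the following property. If $L$ is large enough in terms of $k$ and $K$, then for all admissible $\mathbf y$, all directions of the centres and all $\pi$,
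$$
\Big|\nu_{\mathbf y}[\Pi(\lambda_1,\dots,\lambda_k)=\pi]-\frac1{(2k-1)!!}\Big|\leq\varepsilon_k(K).
$$
\end{proposition}
\begin{proof}
Reversing a centre only exchanges two labels, so we direct all centres along $e_1$. Write $T_{2i-1}=T^-(y_i)$, $T_{2i}=T^+(y_i)$ and $Q=\bigcup_iQ(y_i)$. Let $E_0$ be the set of edges of the boxes $B(y_i)$.

\textbf{Step 1: A description of $\nu_{\mathbf y}$.}
At a vertex with $r$ links, two given links are paired with probability $1/(r-1)$, and given this, the others are paired uniformly. So the second product in $h_K$ cancels the probability of the pairings along a handle, and the first cancels the weights on $E_0$. Delete the handles and leave legs at their ends $z_j\in T_j$. What remains is a configuration off $Q$ with these legs and with uniform pairings. Its weight is $\prod_{e\notin E_0}w(\nn_e)$, subject to $\nn_e\leq1$ on $E_0\setminus Q$.

Define $\tilde w(j)=\beta^j/j!$ for the current. For the loop O(1) model, define $\tilde w(0)=1$, $\tilde w(1)=x/(1-x)$ and $\tilde w(j)=0$ for $j\geq2$. In both cases,
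$$
w(i)\ \text{is proportional to}\ \sum_j\tbinom ji\tilde w(j),\qquad\text{and}\qquad\sum_{j\geq1}2^j\tilde w(j)=e^{2\beta}-1.
$$
We may thus view the links as a subset of the edges of a multigraph $G$, which has no copy of $e\in Q$, one copy of $e\in E_0\setminus Q$, and $j_e$ copies of $e\notin E_0$. Each choice of $G$, of the ends, and of a subset with the right sources has weight $\prod_{e\notin E_0}\tilde w(j_e)$. The two ends of a handle are always connected in $G$. By \eqref{eq:coset}, we obtain the following version of the loop-cluster coupling \cite{GJ}.
\begin{itemize}
\item The graph $G$ has probability proportional to $2^{\kappa(G)}\prod_{e\notin E_0}2^{j_e}\tilde w(j_e)$.
\item The $z_j$ are uniform in $T_j$, independent of each other and of $G$.
\item Given $G$ and the $z_j$, the links form a uniform subgraph of $G$ with these sources.
\end{itemize}
The set $E_0\cup\{e\mid j_e\geq1\}$ has the FK-Ising law conditioned on all edges of $E_0$ being open. Given this set, each non-zero $j_e$ is either $1$ or a Poisson variable of parameter $2\beta$ conditioned to be positive, so the degrees of $G$ have uniformly bounded moments. By the FKG inequality, we may couple $G$ with an unconditioned FK-Ising configuration $\omega$ so that every edge of $\omega\setminus Q$ has a copy in $G$. Note that every edge of $Q$ can be bypassed by three edges of $E_0\setminus Q$.

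\textbf{Step 2: The geometry of $G$.}
For $v\in D$ and $1\leq n\leq N$, call $(v,n)$ good if the event in (B) holds for $\omega$ in $\Lambda_n(v)$. In that case, let $\mathcal C_n(v)$ be the large cluster. Let $\rho(v)$ be the least $n\leq N+1$ such that $(v,n')$ is good whenever $n\leq n'\leq N$. Let $R(v)-2$ be the maximum of $\rho$ over $v$ and its neighbours in $D$. By (B),
\begin{equation}\label{eq:tail}
\mathbb P[R(v)\geq r]\leq Ce^{-cr}\qquad\text{for all }r.
\end{equation}
Let $\mathtt{Good}$ be the event that $\rho\leq N-1$ on $D$ and $\rho\leq K$ on $\bigcup_jT_j$. Its complement has probability at most $CL^de^{-cN}+CKe^{-cK}$. From now on, assume that $\mathtt{Good}$ holds.

For each $v\in D$, choose a vertex $\hat v\in\mathcal C_{\rho(v)}(v)$. If $v'$ is equal or adjacent to $v$, and $(v',n)$ and $(v,n+1)$ are good, then $\mathcal C_n(v')\subseteq\mathcal C_{n+1}(v)$, because $2n\geq n+1$. So for neighbours $v,v'\in D$, both $\hat v$ and $\hat v'$ belong to $\mathcal C_{R(v)-1}(v)$. After bypassing $Q$, they are joined by a path of $G$ inside $\Lambda_{R(v)}(v)$. If $t\in T_j$, then $\Lambda_{\rho(t)}(t)$ is contained in one of the boxes $B(y_i)$, so $t$ and $\hat t$ are joined by a path of $G$ inside $\Lambda_{R(t)}(t)$. In particular, the sets $T_j$ and all the $\hat v$ lie in one component $G'$ of $G$.

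\textbf{Step 3: Moving the sources.}
Fix $j$, and place the sources other than $z_j$ anywhere in $G'$. Let $F$ be $p_{G'}(\pi;\cdot)$ as a function of $z_j$, and let $g$ be given by Proposition~\ref{prop:energy}, extended by zero off $G'$. Put
$$
W(v)=2\sum_{u\in\Lambda_{R(v)}(v)}\sqrt{\Delta_u}\,g(u).
$$
Summing along self-avoiding paths as in Step 2, we get $|F(\hat v)-F(\hat v')|\leq W(v)$ for neighbours $v,v'\in D$, and $|F(t)-F(\hat t)|\leq W(t)$ for $t\in T_j$.

Join $t\in T_j$ to each $v'\in D$ by a self-avoiding lattice path in $D$ that stays within bounded distance of the straight segment. The fraction of $v'\in D$ whose path visits a given vertex $v$ is at most $C(1+|v-t|)^{1-d}$. Summing along these paths and averaging over $t$ and $v'$,
$$
\Big|\frac1K\sum_{t\in T_j}F(t)-\frac1{|D|}\sum_{v\in D}F(\hat v)\Big|\leq C\sum_{v\in D}a_j(v)W(v),\qquad a_j(v)=\frac1K\sum_{t\in T_j}(1+|v-t|)^{1-d}.
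$$
By the Cauchy--Schwarz inequality and $\|g\|_2\leq6k$, the right-hand side is at most $C\,\Xi_j$, where
$$
\Xi_j^2=\sum_u\Delta_u\Big(\sum_{v\in D}a_j(v)\id[R(v)\geq|u-v|]\Big)^2.
$$
This bound does not depend on the positions of the other sources. We may therefore replace the sources, one after the other, by independent points $\hat v$ with $v$ uniform in $D$. This changes the probability of $\pi$, given $(G,\omega)$, by at most $C\sum_j\Xi_j$. After the replacement, the sources are exchangeable, so the pairing is exactly uniform.

It remains to bound $\Xi_j$. By H\"older's inequality, \eqref{eq:tail} and the moment bound on the degrees, followed by Young's convolution inequality,
$$
\E[\Xi_j^2]\leq C\sum_u\Big(\sum_va_j(v)e^{-c|u-v|}\Big)^2\leq C\|a_j\|_{\ell^2(\Z^d)}^2.
$$
The function $(1+|v|)^{1-d}$ is square-summable because $d\geq3$, and the inner product of two of its translates tends to zero with their distance. Since $a_j$ is an average of $K$ consecutive translates, its norm depends only on $K$ and tends to zero as $K\to\infty$. Together with the bound on the probability that $\mathtt{Good}$ fails, this proves the proposition.
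\end{proof}

\subsection{Frequencies along infinite loops}
We need to be able to connect two loops by a finite modification. For the current, it would be enough to add double links along a path. The next lemma covers both models.

\begin{lemma}\label{lem:surgery}
Every finite set $A\subseteq\Z^d$ is contained in a finite subgraph $H$ of $\Z^d$ with the following property. In any configuration, one can change the links on the edges of $H$ and the pairings at its vertices so that all vertices of $H$ lie in one cluster.
\end{lemma}
\begin{proof}
Call a graph rich if it has two edge-disjoint spanning trees. Since $d\geq3$, a large box satisfies $|E|\geq2(|V|-1)>0$. Let $H_0$ be a minimal subgraph satisfying these inequalities. It has exactly $2(|V(H_0)|-1)$ edges, and none of its non-empty subgraphs has more than $2(|V|-1)$ edges. By the theorem of Nash-Williams \cite{NW}, it is a union of two forests, and so it is rich.

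The union of two rich graphs with a common vertex is rich. To see this, add to each tree of the first graph those edges of the corresponding tree of the second that have an endpoint outside the first graph. This gives two edge-disjoint connected spanning subgraphs. Every edge of $\Z^d$ lies in an image of $H_0$ under an automorphism, so $A$ is contained in a finite rich graph $H$.

Now remove all links on the edges of $H$, and put one link on each edge of the first spanning tree. The vertices of odd degree then form an even subset of $V(H)$. By \eqref{eq:coset}, this is the set of sources of a subset of the second tree. Put one link on each edge of that subset, and pair arbitrarily at the vertices of $H$.
\end{proof}

\begin{lemma}\label{lem:freq}
Suppose that $\theta>0$, and let $h$ be a symmetric local observable. Then $\mu$-almost surely, for every directed link $\lambda$ on an infinite loop,
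$$
\lim_{n\to\infty}h^{(n)}(\lambda)=\frac{\M[h\chi_\infty]}{2\theta}.
$$
\end{lemma}
\begin{proof}
An infinite loop has two \emph{rays}, by which we mean its two halves, considered up to finite initial segments. The \emph{frequency} of a ray is the limit of the averages of $h$ along it. The map $\Su$ is invertible and preserves the finite measure $\M$. By Birkhoff's theorem, the averages of $h$ along $\Su$ and along $\Su^{-1}$ converge almost everywhere to the same limit. As $h$ is symmetric, almost surely
\begin{equation}\label{eq:tworays}
\text{the two rays of every infinite loop have the same frequency.}
\end{equation}
Hence, almost surely, \eqref{eq:tworays} holds in all finite modifications. A finite modification changes neither the set of rays nor their frequencies, since $h$ is local.

We claim that all rays then have the same frequency. Take two rays. By Lemma~\ref{lem:surgery}, we may assume after a finite modification that they lie in the same cluster. So there is a chain of distinct loops $\gamma^0,\dots,\gamma^m$, in which consecutive loops share a vertex, such that $\gamma^0$ contains the first ray and $\gamma^m$ the second. We use induction on $m$, simultaneously over all finite modifications. The case $m=0$ is \eqref{eq:tworays}. For $m\geq1$, exchange partners between a pair of links of $\gamma^0$ and a pair of links of $\gamma^1$ at a common vertex. If $\gamma^1$ is finite, this splices it into $\gamma^0$ and shortens the chain. If $\gamma^1$ is infinite, it creates a loop with one ray from $\gamma^0$ and one from $\gamma^1$. By \eqref{eq:tworays}, the rays of $\gamma^0$ and $\gamma^1$ then all have the same frequency, and we apply the induction hypothesis to $\gamma^1,\dots,\gamma^m$. This proves the claim.

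The common frequency is translation invariant, so by ergodicity it equals a constant $h^*$. Finally, $\M[h\chi_\infty]=\M[h^{(n)}\chi_\infty]\to2\theta h^*$.
\end{proof}

\subsection{The main proof}
Fix $k$, a pairing $\pi$ and continuous functions $f_1,\dots,f_k$ from $[-1,1]^d$ to $[0,1]$. For a local observable $h\geq0$, define
$$
\Sigma_L(h;\pi)=\frac1{|\Lambda_L|^k}\,\mu_L\Big[\sum_{\lambda_1,\dots,\lambda_k}\id[\Pi(\lambda_1,\dots,\lambda_k)=\pi]\prod_{i=1}^kf_i(\lambda_i/L)h(\lambda_i)\Big],
$$
where the sum is over directed links with distinct underlying links. Tuples with two links within a fixed distance of each other, or with a link outside $\Lambda_{L-4N}$, contribute $o(1)$ as $L\to\infty$. By \eqref{eq:lln}, any two local observables $h,h'\geq0$ satisfy
\begin{equation}\label{eq:compare}
\limsup_{L\to\infty}|\Sigma_L(h;\pi)-\Sigma_L(h';\pi)|\leq k\,\M[|h-h'|]\,\max(\M[h],\M[h'])^{k-1}.
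\end{equation}
The next proposition says that cuts at random links of long loops give a uniform pairing, independent of the positions of the cuts.

\begin{proposition}\label{prop:uniform}
We have $\theta>0$. Moreover, with $\sigma=\prod_i\bar f_i/(2k-1)!!$,
$$
\lim_{n\to\infty}\limsup_{L\to\infty}\big|\Sigma_L(\chi_n;\pi)-(2\theta)^k\sigma\big|=0.
$$
\end{proposition}
\begin{proof}
Sum Proposition~\ref{prop:handles} over the admissible positions and the directions of the centres. By \eqref{eq:lln} and $\M[h_K]=1$, this gives
\begin{equation}\label{eq:handlesum}
\limsup_{L\to\infty}|\Sigma_L(h_K;\pi)-\sigma|\leq\varepsilon_k(K).
\end{equation}

\textbf{Most handles lie on infinite loops.}
Put $q_K=\M[h_K\chi_\infty]$, and take $k\geq2$ and all $f_i=1$. If $\lambda_1$ lies on a loop of length at most $n$ and the other links are at distance greater than $n$ from it, then $\Pi$ pairs $1$ with $2$. There are $(2k-3)!!$ such pairings. So by \eqref{eq:lln} and \eqref{eq:handlesum},
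$$
\M[h_K(1-\chi_n)]\leq\frac1{2k-1}+(2k-3)!!\,\varepsilon_k(K).
$$
Letting $n\to\infty$, then $K\to\infty$, and then $k\to\infty$, we find that $q_K\to1$. In particular, $\theta>0$.

\textbf{Sliding the cuts.}
Return to general $k$ and $f_i$. By \eqref{eq:compare},
\begin{equation}\label{eq:long}
\limsup_{L\to\infty}|\Sigma_L(h_K;\pi)-\Sigma_L(h_K\chi_n;\pi)|\leq k(1-q_K).
\end{equation}
In the sum defining $\Sigma_L(h_K\chi_n;\pi)$, substitute $\Su^{j_i}\lambda_i$ for $\lambda_i$, where $0\leq j_i<n$. This is a bijection of the directed links which preserves $\chi_n$. It preserves $\Pi$ if the links are at mutual distances greater than $2n$, and away from the boundary it changes each $f_i$ by $o(1)$. Averaging over $j_1,\dots,j_k$,
\begin{equation}\label{eq:slide}
\Sigma_L(h_K\chi_n;\pi)=\Sigma_L(h_K^{(n)}\chi_n;\pi)+o(1).
\end{equation}
As $n\to\infty$, we have $\chi_n\to0$ on finite loops, and $h_K^{(n)}\to q_K/(2\theta)$ on infinite loops by Lemma~\ref{lem:freq}. By dominated convergence,
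$$
\M\Big[\Big|h_K^{(n)}\chi_n-\frac{q_K}{2\theta}\chi_n\Big|\Big]\longrightarrow0.
$$
Apply \eqref{eq:compare} to these two observables, and combine the result with \eqref{eq:handlesum}, \eqref{eq:long} and \eqref{eq:slide}:
$$
\limsup_{n\to\infty}\limsup_{L\to\infty}\Big|\Big(\frac{q_K}{2\theta}\Big)^k\Sigma_L(\chi_n;\pi)-\sigma\Big|\leq\varepsilon_k(K)+k(1-q_K).
$$
The quantity $\Sigma_L(\chi_n;\pi)$ is bounded and does not depend on $K$. Let $K\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The pairing $\Pi$ determines the partition of $\{1,\dots,k\}$ that records which of the $\lambda_i$ lie on the same loop. A partition with blocks of sizes $n_1,\dots,n_r$ arises from $\prod_j2^{n_j-1}(n_j-1)!$ pairings. Under the uniform pairing, its probability is therefore
$$
\frac{(1/2)^r\prod_j(n_j-1)!}{\frac12\cdot\frac32\cdots(k-\frac12)}.
$$
This is the Ewens sampling formula. It is the law of the partition formed by $k$ independent uniform points in an interval divided according to $\PD(1/2)$, see \cite[Chapters 2 and 3]{Pit}.

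Put $\xi_j=|\gamma_j|/(\theta|\Lambda_L|)$ and $P_m=\sum_j\xi_j^m$. Let $m_1,\dots,m_s\geq2$ have sum $k$. Then $(2\theta|\Lambda_L|)^kP_{m_1}\cdots P_{m_s}$ counts the $k$-tuples of directed links, divided into groups of sizes $m_1,\dots,m_s$, in which each group lies on one loop. Tuples with a repeated link, or with a group on a loop of length at most $n$, contain two links within bounded distance, so they are negligible. By Proposition~\ref{prop:uniform} with $f_i=1$, the expectation $\mu_L[P_{m_1}\cdots P_{m_s}]$ thus converges to its value under $\PD(1/2)$. The limiting power sums are bounded, so $(P_m)_{m\geq2}$ converges in law.

By \eqref{eq:lln}, there is $C\geq1$ such that $\sum_j\xi_j\leq C$ with probability tending to one. The non-increasing, non-negative sequences with sum at most $C$ form a compact set in the product topology. On this set, the map $(\xi_j)\mapsto(P_m)_{m\geq2}$ is continuous and injective, and hence a homeomorphism onto its image. It follows that $(\xi_j)$ converges in law to $\PD(1/2)$.

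By linearity, Proposition~\ref{prop:uniform} holds for all continuous $f_i$. Take $k=2$ and $f_1=f_2=f-\bar f$, and sum over the two pairings for which $\lambda_1$ and $\lambda_2$ lie on one loop. Short loops are again negligible, and we obtain
$$
\mu_L\Big[\sum_j\Big(\frac1{|\Lambda_L|}\sum_{\lambda\in\gamma_j}\big(f(\lambda/L)-\bar f\big)\Big)^2\Big]\longrightarrow0.
$$
This proves the equidistribution.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ends}]
\textbf{Infinitely many loops.}
Fix $k$. We apply Proposition~\ref{prop:handles} with $2k$ handles, and with $K$ so large that every pairing has probability at least $\frac12/(4k-1)!!$. Place the handles well apart, with $k$ of them in a fixed box $\Lambda_r$ and the other $k$ at distance about $L/2$ from the origin. Choose a pairing that matches every end of a near handle with an end of a far handle. The observable $h_K$ is bounded, and the $\mu_L$-probability that all the handles are present is bounded below. So with $\mu_L$-probability bounded below uniformly in $L$, there are $2k$ link-disjoint pieces of loops from $\Lambda_r$ to the complement of $\Lambda_{L/4}$. Passing to the limit, with positive $\mu$-probability there are at least $2k$ rays, and hence at least $k$ infinite loops. By ergodicity, this holds almost surely, for every $k$.

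\textbf{Uniqueness.}
The number of infinite clusters is almost surely constant. Lemma~\ref{lem:surgery} allows us to merge any finite number of them, so the constant is $1$ or $\infty$. In the second case, merging three clusters produces a cluster with at least three ends. This is impossible, since the clusters of a translation-invariant percolation on $\Z^d$ have at most two ends \cite{BK}, \cite[Exercise 7.24]{LP}.

\textbf{One end.}
Suppose that the infinite cluster $\mathcal C$ has two ends. For some deterministic $r$, there is then almost surely a ball of radius $r$, for the graph metric of $\mathcal C$, that separates the ends. Call such balls gates. A gate meets only finitely many loops, so some infinite loop avoids a gate.

Let $\gamma$ be any such loop. Both of its rays converge to the same end. Let $\zeta$ be an infinite path in $\mathcal C$ which starts on $\gamma$ and converges to the other end. Every gate avoided by $\gamma$ meets $\zeta$, so it lies within distance $2r$ of $\zeta$. The distance to $\zeta$ tends to infinity along both rays of $\gamma$. Hence the distance to the union of the gates avoided by $\gamma$ is minimised on a finite, non-empty set of vertices of $\gamma$. Let each link of $\gamma$ send mass one, divided equally, to these vertices. The expected mass sent per site is finite, while some vertices receive infinite mass. This contradicts the mass-transport principle.
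\end{proof}

\begin{remark}[The range of $\beta$]\label{rem:sharp}
The coupling in Step 1 of the proof of Proposition~\ref{prop:handles}, without handles, is valid for all $\beta$ and places each loop inside an FK-Ising cluster. For $\beta\leq\beta_c$, the wired FK-Ising measure has no infinite cluster, by \cite{ADS} when $\beta=\beta_c$. So two distant links lie on the same loop with vanishing probability, and $|\gamma_1|/|\Lambda_L|\to0$ in probability. Macroscopic loops therefore occur if and only if $\beta>\beta_c$.
\end{remark}

\section{Open problems}
The proof passes through the ergodic theorem and gives no rate of convergence. In particular, it does not describe the shape of a loop on scales between the lattice spacing and the size of the box.
\begin{question}
For $d\geq3$ and $\beta>\beta_c$, does an infinite loop converge to Brownian motion under diffusive scaling?
\end{question}

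Proposition~\ref{prop:uniform} averages over the positions of the cuts. Benassi and Ueltschi also formulate their conjecture at prescribed positions \cite[Section 4.4]{BU}, and we have not proved that version.
\begin{question}
Is the pairing asymptotically uniform for cuts on long loops at any positions whose mutual distances tend to infinity?
\end{question}

Finally, Proposition~\ref{prop:energy} holds on every graph, while the handles and the input (B) are specific to $\Z^d$.
\begin{question}
For which sequences of finite transitive graphs do the loops of the supercritical Ising model have $\PD(1/2)$ lengths?
\end{question}

\end{document}
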